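\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Bellman equations with L\'evy operators]{Maximal $L_p$-regularity for parabolic and elliptic Bellman equations with arbitrary L\'evy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic and elliptic equations in the whole space in which a convex, uniformly elliptic function is applied to finitely many L\'evy operators. Under a sector condition on the symbols, unique solvability and maximal regularity are proved in $L_p$ for all large $p$. The operators may be singular, degenerate, nonsymmetric and of different orders, and no scaling is assumed. The constants do not depend on the dimension. The sector condition is necessary for the parabolic estimate. The proof rests on an entropy bound for invariant densities and on obstacle problems, and uses neither a Harnack inequality nor the Evans--Krylov theorem.
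\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathfrak L$ be the class of all L\'evy operators on $\R^d$, that is, of the operators
\[
A\varphi(x)=b\cdot\nabla\varphi(x)+\operatorname{tr}(QD^2\varphi(x))+\int\big[\varphi(x+y)-\varphi(x)-1_{|y|\le1}\,y\cdot\nabla\varphi(x)\big]\pi(dy),
\]
where $b\in\R^d$, $Q\ge0$ and $\pi$ is a nonnegative measure with $\int|y|^2\wedge1\,d\pi<\infty$. The symbol $\psi$ of $A$ is defined by $Ae^{i\xi\cdot x}=\psi(\xi)e^{i\xi\cdot x}$, so that $\Re\psi\le0$.

Fix $L_0,L_1,\dots,L_N\in\mathfrak L$ with symbols $\psi_0,\dots,\psi_N$, and a convex function $F$ on $\R^N$ with $F(0)=0$ and $\delta\le\partial_kF\le\delta^{-1}$. We consider, for $\lambda\ge0$, the Cauchy problem
\begin{equation}\label{par}
\begin{aligned}
\partial_tu&=L_0u+F(L_1u,\dots,L_Nu)-\lambda u+f\quad\text{in }E=[0,T]\times\R^d,\\
u(0,\cdot)&=0,
\end{aligned}
\end{equation}
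and, for $\lambda>0$, its stationary version
\begin{equation}\label{ell}
\lambda u-L_0u-F(L_1u,\dots,L_Nu)=f\quad\text{in }\R^d.
\end{equation}
These are the Bellman equations for a sum of independent L\'evy processes, $N$ of which are run at speeds chosen by a controller. We prove that both problems are uniquely solvable for $f\in L_p$, $p\ge p_0$, with
\begin{equation}\label{goal}
\sum_{k=1}^N\|L_ku\|_{p}\le Cp\,\|f\|_{p}.
\end{equation}
The only hypothesis on the operators is
\begin{equation}\label{sector}
|\Im\psi_k(\xi)|\le K\sum_{j=0}^N|\Re\psi_j(\xi)|,\qquad\xi\in\R^d,\ 1\le k\le N.
\end{equation}
It is void for symmetric operators, and it is necessary for the parabolic estimate even when $F$ is linear. The numbers $p_0$ and $C$ depend only on $N,\delta,K$.

For linear $F$ much is known. Kernels comparable to the stable one were treated in \cite{DK}, and singular measures comparable to stable measures in \cite{Z}. Mikulevi\v cius and Phonsom \cite{MP} proved \eqref{goal} for nonsymmetric operators controlled by a scaling function, by checking the H\"ormander condition. Recent work allows very singular time-dependent measures of a fixed order \cite{DR} and square-Dini coefficients \cite{DJK}. For symmetric measures, the multiplier theorem of Ba\~nuelos and Bogdan \cite{BB} needs no scaling at all.

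For nonlinear $F$ and second order operators, estimates of the type \eqref{goal} are due to Caffarelli \cite{C} and Wang \cite{W}; see also \cite{Kr}, and \cite{BE} for two operators and $p=2$. Their proofs use the Aleksandrov estimate, the Krylov--Safonov theory and interior bounds for second derivatives. Nonlocal Bellman equations have a H\"older theory when the kernels are comparable to the stable one \cite{CS,DZ}. The closest $L_p$ result known to us is Kitano's \cite{Ki}. It concerns elliptic equations with the kernels $(Ay\cdot y)|y|^{-d-\sigma-2}$, for which Guillen and Schwab \cite{GS} had found an Aleksandrov estimate. For the family of all kernels comparable to the stable one, that estimate can fail in every $L_p$, $p<\infty$ \cite{JX}. Some restriction on the size of the family is therefore needed. Here it is the finite number of control parameters.

A general L\'evy operator has no associated family of balls, and its semigroup need not be smoothing. So the tools just listed are unavailable, and we argue in three steps.
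\begin{enumerate}
\item Invariant densities of the controlled process satisfy a reverse H\"older inequality. For diffusions this is a theorem of Fabes and Stroock \cite{FS}. We derive it from the decay of entropy along a semigroup.
\item By duality, this yields barriers with small support. They imply a lower bound for the measure of a contact set.
\item An obstacle problem truncates the solution at a level $\mu$, and by convexity the truncation is almost a supersolution. Step (2), applied to the difference, shows that a second order quantity $v$ lies near $\mu$ on a set at least comparable in measure to the set where it clearly exceeds $\mu$. This gives \eqref{goal}.
\end{enumerate}
Several ingredients are borrowed. Monotonicity along a heat flow is a standard device for singular integrals \cite{PV}. Testing a form on functions with an oscillating phase appears in \cite{MV}. The contact argument imitates the method of sliding paraboloids \cite{Sa}. Obstacle problems underlie Hopf's maximal lemma, and replace the Calder\'on--Zygmund decomposition in \cite{OSS}. Weak limits are identified by Minty's method, as in \cite{E}. We do not determine the best $p_0$, and we do not treat functions $F$ that depend on $(t,x)$.

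Section 2 contains the statements and examples. Steps (1) and (2) are carried out in Section 3, on a finite abelian group. Section 4 contains step (3) and the proofs of the theorems. Two approximation lemmas are placed in the Appendix.

\section{Notation and Main Results}

We write $\|\cdot\|_p$ for the $L_p$-norm on the whole underlying space, and $u_\pm$ for the positive and negative parts of $u$. Functions are real unless stated otherwise. Unless other dependence is indicated, the letter $C$ stands for constants depending only on $N,\delta,K$. We assume $0<\delta\le1\le K$.

For $1<p<\infty$, let $H_p(\R^d)$ be the closure of $C_0^\infty(\R^d)$ in the norm $\|u\|_p+\sum_{j=0}^N\|L_ju\|_p$. By Lemma \ref{core}, it consists of all $u\in L_p$ such that the distributions $L_ju$ are in $L_p$. The operator $L_0-\partial_t$ is a L\'evy operator on $\R^{d+1}$. Using it in place of $L_0$ we obtain the space $H_p(\R^{d+1})$. Let $\mathcal H_p(E)$ consist of the restrictions to $E$ of those functions in $H_p(\R^{d+1})$ that vanish for $t<0$. This incorporates the initial condition.

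\medskip
\textbf{Assumption F$(\delta)$.} \emph{The function $F:\R^N\to\R$ is convex, $F(0)=0$, and $\delta s\le F(z+se_k)-F(z)\le\delta^{-1}s$ for all $z\in\R^N$, $s>0$, $1\le k\le N$.}

\medskip
\textbf{Assumption S$(K)$.} \emph{The operators $L_0,\dots,L_N\in\mathfrak L$ satisfy \eqref{sector}.}

\medskip
Our result for the elliptic problem is the following.

\begin{theorem}\label{T1}
There are $p_0=p_0(N,\delta,K)$ and $C=C(N,\delta,K)$ with the following property. Let \textbf{F}$(\delta)$ and \textbf{S}$(K)$ hold, $p_0\le p<\infty$ and $\lambda>0$. Then for every $f\in L_p(\R^d)$ equation \eqref{ell} has exactly one solution $u\in H_p(\R^d)$, and
\[
\sum_{j=0}^N\|L_ju\|_p\le Cp\,\|f\|_p,\qquad\|u\|_p\le\frac C\lambda\|f\|_p.
\]
\end{theorem}

For the parabolic problem the sector condition is sharp.

\begin{theorem}\label{T2}
a) Let \textbf{F}$(\delta)$ and \textbf{S}$(K)$ hold, $p_0\le p<\infty$ and $\lambda\ge0$. Then for every $f\in L_p(E)$ problem \eqref{par} has exactly one solution $u\in\mathcal H_p(E)$, and
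\begin{align}
\|(\partial_t-L_0)u\|_{L_p(E)}+\sum_{k=1}^N\|L_ku\|_{L_p(E)}&\le Cp\,\|f\|_{L_p(E)},\label{pe}\\
\|u\|_{L_p(E)}&\le C(\lambda^{-1}\wedge T)\|f\|_{L_p(E)}.\notag
\end{align}

b) Let $L_0,\dots,L_N\in\mathfrak L$ and $F(z)=z_1+\dots+z_N$. Suppose that, for some $p\in(1,\infty)$, inequality \eqref{pe} holds for all $u\in C_0^\infty((0,T)\times\R^d)$, with $f$ defined by \eqref{par} and with a constant independent of $\lambda$ and $T$. Then \textbf{S}$(K)$ holds for some $K$.
\end{theorem}

Uniqueness comes from an estimate for linear operators with measurable coefficients.

\begin{theorem}\label{T3}
Let \textbf{S}$(K)$ hold, $p_0\le p<\infty$, $\lambda>0$, and let $a_k:\R^d\to[\delta,\delta^{-1}]$ be measurable. Then
\[
\lambda\|u_+\|_p\le C\Big\|\Big(\lambda u-L_0u-\sum_{k=1}^Na_kL_ku\Big)_+\Big\|_p,\qquad u\in H_p(\R^d).
\]
\end{theorem}

\begin{remark}
If \eqref{sector} also holds for $k=0$, we can count $L_0$ among the controlled operators. Then $\partial_tu$ and $L_0u$ are estimated separately in \eqref{pe}. Concave $F$ are covered by replacing $u$ with $-u$.
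\end{remark}

\begin{remark}
Small $p$ must be excluded, already in the second order case. Take Pucci's maximal operator with ellipticity constants $\theta<1$ and $1$, and suppose $\gamma=(d-1)\theta-1>0$. The operator annihilates $|x|^{-\gamma}$ away from the origin. Cutting this function off near $0$ and near $\infty$ shows that \eqref{goal} fails for $p=d/(\gamma+2)$, which tends to $1/\theta$ as $d\to\infty$. The linear growth in $p$ in \eqref{goal} is that of the second order Riesz transforms, so it cannot be improved.
\end{remark}

\subsection{Examples}

(0) Any symmetric operators $L_1,\dots,L_N$ are allowed, together with any $L_0$. They may have logarithmic order or purely atomic measures, or act on different variables. The nonsymmetric scalable operators of \cite{MP} satisfy $|\Im\psi|\le c|\Re\psi|$ (see \cite[Section 3.3]{MP}). So they are allowed too, each with its own scaling function.

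(1) \emph{The maximum of finitely many operators.} Let $A_1,\dots,A_N\in\mathfrak L$ satisfy such a sector inequality. Suppose $A_k-\eps A_j\in\mathfrak L$ for some $\eps\in(0,1]$ and all $j,k$. This holds, for instance, for symmetric pure jump operators with comparable L\'evy measures. Put $L_k=A_k-\frac{\eps}{2N}\sum_jA_j$. Then
\[
\max_kA_ku=\max_kL_ku+\frac{\eps}{(2-\eps)N}\sum_kL_ku,
\]
so the theorems apply to $\partial_tu=\max_kA_ku+f$.

(2) \emph{Second order equations.} By the Motzkin--Wasow lemma \cite{MW}, all symmetric matrices with eigenvalues in $[\theta,1]$ can be written as $\sum_ka_k\,w_k\otimes w_k$, with fixed vectors $w_1,\dots,w_N$ and $a_k\in[\delta,\delta^{-1}]$. Hence every convex uniformly elliptic function of $D^2u$ vanishing at $0$ has the form $F(\partial^2_{w_1}u,\dots,\partial_{w_N}^2u)$. We recover the whole space form of the estimates in \cite{C,W} for large $p$. For $F(\Delta_{x_1}u,\dots,\Delta_{x_N}u)$ with $x_k\in\R^{d_k}$, the constants do not depend on $d_1,\dots,d_N$.

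(3) \emph{Critical Hamilton--Jacobi equations} (see \cite{Si} for their H\"older theory). Let $H$ be convex and Lipschitz, with $H(0)=0$, and consider
\[
\partial_tu+(-\Delta)^{1/2}u=H(\nabla u)+f.
\]
Take the operators $-(-\Delta)^{1/2}$ and $\pm\partial_1,\dots,\pm\partial_d$, and the function $F(z_0,z^+,z^-)=z_0+H(z^+)+c\sum_k(z_k^++z_k^-)$ with $c=1+\operatorname{Lip}H$. Theorem \ref{T2} bounds $\partial_tu$ and $\nabla u$ in $L_p(E)$ for large $p$, however large $\operatorname{Lip}H$ is.

\section{Auxiliary results}

In this section $G$ is a finite abelian group. The symbol $\int$ denotes the average over $G$, and $|\Gamma|=\int1_\Gamma$. We are given operators
\[
L_ju(x)=\sum_{y\in G}\pi_j(y)[u(x+y)-u(x)],\qquad\pi_j\ge0,\quad0\le j\le N.
\]
They commute with each other and with their adjoints, and $\int L_ju=0$. Put $L=L_0+\dots+L_N$. The sector condition takes the form
\begin{equation}\label{form}
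\Big|\Im\int\bar g\,L_kg\Big|\le-K\Re\int\bar g\,Lg,\qquad g:G\to\mathbf C,\ 1\le k\le N.
\end{equation}
Throughout the section we assume \eqref{form}, \textbf{F}$(\delta)$, and $\pi_0>0$ on $G$.

\subsection{Extremal operators and an obstacle problem}

Let $\bA_0=[\delta,\delta^{-1}]^N$ and $\bA=[\delta/2,2\delta^{-1}]^N$. For $a\in\bA$ put $L_a=L_0+\sum_ka_kL_k$. Set $|\bL u|=\sum_{k=1}^N|L_ku|$ and
\[
\cF[u]=L_0u+F(L_1u,\dots,L_Nu),\quad\cP_0u=\max_{a\in\bA_0}L_au,\quad\cP u=\max_{a\in\bA}L_au.
\]
The same notation will be used on $\R^d$. The operators $\cP_0$ and $\cP$ are sublinear. If $u-w$ attains its maximum at $x$, then $\cP u(x)\le\cP w(x)$, and likewise for $\cP_0$. All subgradients of $F$ lie in $\bA_0$. Hence, with $F^*$ the Legendre transform of $F$,
\begin{equation}\label{leg}
\cF[u]=\max_{a\in\bA_0}\,(L_au-F^*(a)),\qquad\cF[u]-\cF[w]\le\cP_0(u-w).
\end{equation}
Also,
\begin{equation}\label{gap}
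\cP u\ge\cP_0u+\tfrac\delta2|\bL u|,\qquad\cP(-u)\le-\cP_0u+\tfrac2\delta|\bL u|.
\end{equation}
Consequently, at any given point and for any $t\ge0$,
\begin{equation}\label{two}
\cP u\le t\ \text{ and }\ \cP_0u\ge-t\quad\Longrightarrow\quad\cP(-u)\le9\delta^{-2}t.
\end{equation}

\begin{lemma}\label{obst}
Let $U:G\to\R$, $\mu>0$, and let $\mathcal Q$ be either $L$ or $\cP$. Among the functions $W\le U$ with $\mathcal Q(-W)\le\mu$ there is a largest one. It has the following properties.

a) $\mathcal Q(-W)=\mu$ on $\{W<U\}$.

b) $\max_GL_aW\le\max_GL_aU$ for every $a\in\bA$. In particular, $\max\cF[W]\le\max\cF[U]$ and $\max\cP W\le\max\cP U$.

c) If $\mathcal Q=L$, then $\mu|\{W<U\}|\le\int(LU)_+$.
\end{lemma}

\begin{proof}
The constraint says that $L_bW\ge-\mu$ for all $b$ in a fixed compact subset of $\bA$. The class of admissible $W$ contains a constant, is closed, and is stable under taking maxima. So it has a largest element. If a) failed at a point, we could increase $W$ slightly at that point.

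b) Let $c=\max L_aU$. For small $h>0$ the operator $T=I+hL_a$ is a convolution with a probability measure. Hence $TW-hc\le TU-hc\le U$ and $L_b(TW-hc)=TL_bW\ge-\mu$. By maximality $TW-hc\le W$, that is, $L_aW\le c$. The assertion about $\cF$ follows from \eqref{leg}.

c) Off $\Omega=\{W<U\}$ we have $L(U-W)\ge0$. Therefore $0\ge\int_\Omega L(U-W)=\int_\Omega LU+\mu|\Omega|$. It remains to note that $\int(LU)_-=\int(LU)_+$.
\end{proof}

\subsection{Estimates of invariant densities}

We call $m:G\to[0,\infty)$ an \emph{invariant density} if there is $a:G\to\bA$ such that
\begin{equation}\label{inv}
L_0^*m+\sum_{k=1}^NL_k^*(a_km)=0.
\end{equation}
Since $\pi_0>0$, such an $m$ is either identically zero or strictly positive. The next lemma is the only place where the sector condition is used.

\begin{lemma}\label{ent}
Let $\Psi(t)=\int_1^{t\vee1}\log s\,ds$ and $B=1+4N\delta^{-2}$. If $m$ is an invariant density with $\int m\le1$, then
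\[
\int\Psi(m)\le C\int(Bm-1)_+.
\]
\end{lemma}

\begin{proof}
We may assume $m>0$. For $s\ge0$ put $M=e^{sL^*}m$ and $M_k=e^{sL^*}(a_km)$. From now on $a_k$ denotes $M_k/M$, and $a_0=1$. Then $a=(a_1,\dots,a_N)$ takes values in $\bA$, and \eqref{inv} holds for the pair $(M,a)$ at every $s$. Since $\pi_0>0$, we have $M\to\int m$ as $s\to\infty$.

For a function $w$ on $G$ we write $w=w(x)$, $w^y=w(x+y)$ and $\nabla w=w^y-w$. For a function $Z$ of $(x,y)$ we put
\[
\langle Z\rangle_j=\frac1{\#G}\sum_{x,y}\pi_j(y)Z(x,y),\qquad\langle Z\rangle=\sum_{j=0}^N\langle Z\rangle_j.
\]
Note that $\langle\nabla w\rangle_j=0$. Let $\theta=(\sqrt M-1)_+$ and $\theta_*=\min(\theta,\theta^y)$. With the Euclidean norm on $\R^N$, set
\[
X=\langle|\nabla\theta|^2\rangle,\qquad Y=\langle1_{\{M^y>1\}}M|\nabla a|^2\rangle.
\]
We have $\theta_*^2\le1_{\{M^y>1\}}M$, so $\langle\theta_*^2|\nabla a|^2\rangle\le Y$.

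1. \emph{Estimate of $Y$.} Let $H=M+\sum_kM_k^2/M=M(1+|a|^2)$, so that $M\le H\le BM$. As a function of $(M,M_1,\dots,M_N)$, $H$ is convex. Its value at $x$ exceeds the value of its tangent plane taken at $x+y$ by exactly $M|\nabla a|^2$. Hence
\[
\partial_sH(x')=L^*H(x')-\sum_{j,y}\pi_j(y)M(x'-y)|a(x')-a(x'-y)|^2.
\]
Multiply by $1_{\{H>1\}}$ and use $1_{\{H>1\}}L^*H\le L^*(H-1)_+$. This gives $\frac d{ds}\int(H-1)_+\le-Y$ for almost every $s$. Therefore
\begin{equation}\label{Y}
\int_0^\infty Y\,ds\le\int(Bm-1)_+.
\end{equation}

2. \emph{Dissipation.} Let $\omega_1(t)=1_{t>1}t^{-3/2}$ and $\omega_2(t)=1_{t>1}(t^{-1}-t^{-3/2})$. For $l=1,2$ define
\[
\eta_l(t)=\int_0^t\omega_l,\qquad\Psi_l(t)=\int_0^t\eta_l,\qquad\Phi_l(t)=\int_0^t\tau\,\omega_l(\tau)\,d\tau,
\]
\[
D_l=\nabla\Phi_l(M)-M\nabla\eta_l(M)=\int_M^{M^y}(t-M)\omega_l(t)\,dt\ge0.
\]
Then $\Psi_1+\Psi_2=\Psi$, $\Psi_1(t)\le2(t-1)_+$ and $\Phi_2(M)=\theta^2$. We have $\frac d{ds}\int\Psi_l(M)=\langle M\nabla\eta_l(M)\rangle=-\langle D_l\rangle$. Since $\Psi_l(\int m)=0$,
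\begin{equation}\label{diss}
\int_0^\infty\langle D_l\rangle\,ds=\int\Psi_l(m).
\end{equation}
Let $\alpha=M\vee1$ and $\alpha'=M^y\vee1$. The inequality $\log t\le2(\sqrt t-1)$ gives
\[
D_1+D_2\ge\alpha'-\alpha-\alpha\log(\alpha'/\alpha)\ge(\sqrt{\alpha'}-\sqrt\alpha)^2=|\nabla\theta|^2.
\]
Thus
\begin{equation}\label{X}
X\le\langle D_1\rangle+\langle D_2\rangle.
\end{equation}

3. \emph{Use of the equation.} Write $\eta=\eta_2(M)$. Testing \eqref{inv} with $\eta$ gives $\sum_j\langle a_jM\nabla\eta\rangle_j=0$. Let $a_j^*=a_j+1_{\{M^y>M\}}\nabla a_j$. This is the value of $a_j$ at whichever of the points $x$, $x+y$ has the larger $M$. Then
\[
a_j^*\,\nabla(\theta^2)=\nabla(a_j\theta^2)-\theta_*^2\nabla a_j.
\]
Since $a_j^*\ge\delta/2$ and $\nabla a_0=0$, we obtain
\begin{equation}\label{test}
\frac\delta2\langle D_2\rangle\le\sum_{j=0}^N\langle a_j^*D_2\rangle_j=-\sum_{k=1}^N\langle\theta_*^2\nabla a_k\rangle_k-\sum_{k=1}^N\langle1_{\{M^y>M\}}M\,\nabla\eta\,\nabla a_k\rangle_k.
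\end{equation}
If $M^y>M$, then
\[
0\le M\nabla\eta\le\sqrt M\int_M^{M^y}1_{t>1}t^{-1/2}dt=2\sqrt M\,\nabla\theta,
\]
and the right side vanishes unless $M^y>1$. So the last sum in \eqref{test} is at most $2\sqrt{XY}$ in absolute value.

4. \emph{Use of the sector condition.} Fix $k$ and $\kappa>0$, and apply \eqref{form} to $g=\theta e^{i\kappa a_k}$. We have
\[
\Im\int\bar gL_kg=\langle\theta\theta^y\sin(\kappa\nabla a_k)\rangle_k,\qquad-\Re\int\bar gLg=\tfrac12\langle|\nabla g|^2\rangle\le X+\kappa^2Y,
\]
because $|\nabla g|\le|\nabla\theta|+\kappa\theta_*|\nabla a_k|$. Next, $\theta\theta^y=\theta_*^2+\theta_*|\nabla\theta|$ and $|\sin t-t|\le t^2$. Hence
\[
|\theta\theta^y\sin(\kappa\nabla a_k)-\kappa\theta_*^2\nabla a_k|\le\kappa\theta_*|\nabla\theta||\nabla a_k|+\kappa^2\theta_*^2|\nabla a_k|^2.
\]
It follows that
\[
|\langle\theta_*^2\nabla a_k\rangle_k|\le K\kappa^{-1}X+(K+1)\kappa Y+\sqrt{XY}.
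\]
The infimum of the right side over $\kappa$ is at most $(2K+2)\sqrt{XY}$.

5. By \eqref{test} and Steps 3 and 4, $\langle D_2\rangle\le C\sqrt{XY}$. Together with \eqref{X} this gives $\langle D_2\rangle\le\langle D_1\rangle+C^2Y$. Integrating in $s$ and using \eqref{Y} and \eqref{diss}, we get
\[
\int\Psi(m)\le2\int\Psi_1(m)+C^2\int(Bm-1)_+\le(4+C^2)\int(Bm-1)_+.\qedhere
\]
\end{proof}

\begin{corollary}\label{geh}
There is $q=q(N,\delta,K)>1$ such that, for every invariant density $m$ and every $t\ge\int m$,
\[
\int(m-t)_+^q\le Ct^{q-1}\int(m-t)_+.
\]
\end{corollary}

\begin{proof}
Assume $m\ne0$ and put $I(t)=\int(m-t)_+$. Apply Lemma \ref{ent} to $m/(Bt)$, and note that $\Psi(\tau)\ge(\tau-R)_+\log R$ for $R>1$. This gives $I(RBt)\le CB\,I(t)/\log R$. Fix $R$ so that $CB/\log R\le1/2$, and define $\gamma>0$ by $(RB)^\gamma=2$. Iterating, we find $I(s)\le2(t/s)^\gamma I(t)$ for $s\ge t$. With $q=1+\gamma/2$,
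\[
\int(m-t)_+^q=q(q-1)\int_t^\infty(s-t)^{q-2}I(s)\,ds\le Ct^{q-1}I(t).\qedhere
\]
\end{proof}

\subsection{Barriers and contact sets}

Let $r=q/(q-1)$ and $C_0=21\delta^{-2}$. For $f:G\to\R$ and $\eps>0$ put
\[
J(f,\eps)=\int1_{\{|f|>\eps\}}\,(|f|/\eps)^r.
\]
For $p\ge2r$ we have
\begin{equation}\label{Jint}
\int_0^\infty p\eps^{p-1}J(f,\eps)\,d\eps=\frac p{p-r}\|f\|_p^p\le2\|f\|_p^p.
\end{equation}

\begin{lemma}\label{bar}
There is $C_1=C_1(N,\delta,K)$ such that, whenever $C_1J(f,\eps)<1$, one can find $\beta:G\to[0,\infty)$ with
\[
\cP\beta\le C_0\eps-|f|,\qquad|\{\beta>0\}|\le2C_1J(f,\eps).
\]
\end{lemma}

\begin{proof}
By homogeneity let $\eps=1$. Put $h=|f|1_{\{|f|>1\}}$, $J=\int h^r$ and $\Lambda=C_1J<1$. Note that $\int h\le J$. If $J=0$, take $\beta=0$. So let $J>0$.

1. We claim that, if $C_1$ is large, every invariant density $m$ satisfies
\begin{equation}\label{dual}
\int mh\le I(t)+\Lambda t\quad\text{for all }t\ge0,\qquad\text{where }I(t)=\int(m-t)_+.
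\end{equation}
Let $\bar m=\int m$. For $t\ge\bar m$, Corollary \ref{geh} and the H\"older and Young inequalities give
\begin{equation}\label{young}
\int mh\le tJ+(CI(t))^{1/q}(tJ)^{1/r}\le I(t)+C'tJ.
\end{equation}
For $\bar m/2\le t<\bar m$, use \eqref{young} at $\bar m$ to get $\int mh\le I(t)+2C'tJ$. Now let $t<\bar m/2$. Then $I(t)\ge\bar m/2$. The first inequality in \eqref{young}, taken at $\bar m$, gives $\int mh\le\bar m(J+C^{1/q}J^{1/r})$. This is at most $\bar m/2$ if $C_1$ is large, since $J<1/C_1$. The claim follows.

2. Consider the convex cone and the compact convex set
\[
\mathcal C=\{g:\ g\ge\cP\zeta\text{ for some }\zeta\},\qquad\mathcal K=\Big\{\chi-h:\ 0\le\chi\le1,\ \int\chi\le\Lambda\Big\}.
\]
We show that $\mathcal K$ meets the closure of $\mathcal C$. Otherwise there is a function $m$ with $\int mg\ge0$ for $g\in\mathcal C$ and $\int mg<0$ for $g\in\mathcal K$. Since $\mathcal C$ contains all nonnegative functions, $m\ge0$. As $a$ ranges over the maps $G\to\bA$, the left sides of \eqref{inv} form a compact convex set. Its support function is $\zeta\mapsto\int m\cP\zeta$, which is nonnegative. So this set contains $0$, and $m$ is an invariant density. Choose $t\ge0$ and $\chi$ with $1_{\{m>t\}}\le\chi\le1_{\{m\ge t\}}$ and $\int\chi=\Lambda$. Then $\int m\chi=I(t)+\Lambda t\ge\int mh$ by \eqref{dual}, a contradiction.

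Hence there are $\zeta$ and $\chi$ with $0\le\chi\le1$, $\int\chi\le\Lambda$ and $\cP\zeta\le\chi+\Lambda-h$. In particular,
\[
\cP\zeta\le2-h,\qquad\int(L\zeta)_+\le2\Lambda.
\]

3. Let $W$ be given by Lemma \ref{obst} with $U=\zeta$, $\mu=1$ and $\mathcal Q=L$. Put $\beta=\zeta-W\ge0$. By part c) of that lemma, $|\{\beta>0\}|\le2\Lambda$. By part b), $\cP W\le2$. Since $\cP_0W\ge LW\ge-1$, \eqref{two} gives $\cP(-W)\le18\delta^{-2}$. Thus
\[
\cP\beta\le2-h+18\delta^{-2}\le C_0-|f|.\qedhere
\]
\end{proof}

The next lemma replaces Aleksandrov's lower bound for the measure of the contact set.

\begin{lemma}\label{cont}
Let $\eps>0$ and $\cP_0\phi\ge-\eps$ on $G$. Then there is a set $\Gamma\subset\{\phi>0\}$ such that
\[
|\{\phi>0\}|\le C|\Gamma|,\qquad\cP(\pm\phi)\le C\eps\ \text{ on }\Gamma.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{obst} with $U=-\phi_+$, $\mu=\eps$ and $\mathcal Q=\cP$, and put $w=-W$. Then $w\ge\phi_+$ and $\cP w\le\eps$, with $\cP w=\eps$ on $\{w>\phi_+\}$. Let $\Gamma=\{w=\phi>0\}$. At a point of $\Gamma$ the function $\phi-w$ attains its maximum, so
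\[
-\eps\le\cP_0\phi\le\cP\phi\le\cP w\le\eps\quad\text{on }\Gamma.
\]
By \eqref{two}, $\cP(-\phi)\le9\delta^{-2}\eps$ on $\Gamma$. We have also shown that
\[
\cP w\ge\eps-2\eps1_\Gamma\quad\text{on }\{w>0\}.
\]

Let $f=2\eps1_\Gamma$ and $\eps'=\eps/(2C_0)$, so that $J(f,\eps')=(4C_0)^r|\Gamma|$. If $C_1J(f,\eps')\ge1$, the measure estimate is trivial. Otherwise Lemma \ref{bar} gives $\beta\ge0$ with $|\{\beta>0\}|\le C|\Gamma|$ and
\[
\cP\beta\le\eps/2-2\eps1_\Gamma<\cP w\quad\text{on }\{w>0\}.
\]
Hence $w-\beta$ cannot have a positive maximum. So $\phi\le w\le\beta$, and $\{\phi>0\}\subset\{\beta>0\}$.
\end{proof}

\section{Proof of the main results}

We first obtain two a priori estimates on a finite group and carry them over to $\R^d$. Solutions are then constructed by approximating the $L_j$ with bounded operators. The parabolic problem is treated as an elliptic one in $\R^{d+1}$.

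\subsection{$L_p$-estimates on a finite group}

\begin{proposition}\label{fin}
Let $G$ be a finite abelian group, let \eqref{form} and \textbf{F}$(\delta)$ hold, and let $2r\le p<\infty$. Then for all $u:G\to\R$, $V:G\to[0,\infty)$ and $\lambda>0$,
\begin{align}
\sum_{j=0}^N\|L_ju\|_p&\le Cp\,\|\cF[u]\|_p,\label{A}\\
\lambda\|u_+\|_p&\le C\,\big\|\big((\lambda+V)u-\cP_0u\big)_+\big\|_p.\label{B}
\end{align}
\end{proposition}

\begin{proof}
Adding a positive constant to $\pi_0$ preserves \eqref{form}, and both sides of \eqref{A} and \eqref{B} are continuous in $\pi_0$. So we may assume $\pi_0>0$.

1. Let $f=\cF[u]$ and $v=\cP(-u)$. We prove that there is $C_2=C_2(N,\delta,K)\ge1$ such that, for all $\mu,\eps>0$,
\begin{equation}\label{key}
|\{v>\mu+C_2\eps\}|\le C_2\,|\{|v-\mu|\le C_2\eps\}|+C_2J(f,\eps).
\end{equation}
We may assume $C_1J(f,\eps)<1$, since otherwise \eqref{key} is trivial. Let $\beta$ be the barrier of Lemma \ref{bar}, and put $U=u+\beta$. By \eqref{leg},
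\[
\cF[U]\le f+\cP\beta\le C_0\eps.
\]
Let $W\le U$ be given by Lemma \ref{obst} with $\mathcal Q=\cP$ and the level $\mu$. By part b) of that lemma, $\cF[W]\le C_0\eps$. This is where convexity enters. Set
\[
\phi=u-\beta-W=(U-W)-2\beta.
\]
By \eqref{leg}, $f-C_0\eps\le\cF[u]-\cF[W]\le\cP_0\phi+\cP\beta$. Hence $\cP_0\phi\ge-2C_0\eps$ on $G$. Lemma \ref{cont} provides $\Gamma\subset\{\phi>0\}$ with $|\{\phi>0\}|\le C|\Gamma|$ and $\cP(\pm\phi)\le C\eps$ on $\Gamma$.

Consider a point where $\beta=0$. It is a minimum point of $\beta$, so $\cP(-\beta)\le0$ there. Also $\cP\beta\le C_0\eps$.

Suppose that the point is in $\Gamma$. Then $W<U$, so $\cP(-W)=\mu$ at this point. From $-u=-W-\phi-\beta$ and sublinearity we get
\[
v\le\mu+\cP(-\phi)+\cP(-\beta),\qquad\mu\le v+\cP\phi+\cP\beta.
\]
Thus $|v-\mu|\le C\eps$.

Suppose instead that $\phi\le0$ at the point. Then $W=U$ there, so $\cP(W-U)\le0$. From $-u=-W+(W-U)+\beta$ we get $v\le\mu+C_0\eps$.

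Therefore
\begin{align*}
|\{v>\mu+C_0\eps\}|&\le|\{\phi>0\}|+|\{\beta>0\}|\\
&\le C|\{|v-\mu|\le C\eps\}|+C|\{\beta>0\}|,
\end{align*}
and \eqref{key} follows.

2. Let $\tau=1/(12C_2p)$, and take $\eps=\tau\mu/C_2$ in \eqref{key}. Multiply by $p\mu^{p-1}$ and integrate in $\mu$. By \eqref{Jint},
\[
(1+\tau)^{-p}\|v_+\|_p^p\le C_2\big[(1-\tau)^{-p}-(1+\tau)^{-p}\big]\|v_+\|_p^p+2C_2(C_2/\tau)^p\|f\|_p^p.
\]
Here $(1+\tau)^{-p}\ge1/2$, and the square bracket is at most $3\tau p=1/(4C_2)$. Hence $\|v_+\|_p\le Cp\|f\|_p$.

By \eqref{leg} and $\cF[0]=0$, we have $\cP_0(-u)\ge-f$. So \eqref{gap} gives $\frac\delta2|\bL u|\le v+f$. Finally, $|L_0u|\le|f|+\delta^{-1}|\bL u|$. This proves \eqref{A}.

3. Let $h=((\lambda+V)u-\cP_0u)_+$, and suppose $C_1J(h,\eps)<1$. Let $\beta$ be the barrier for $h$ and $\eps$. If $u-\beta$ has a positive maximum, then at the maximum point $u>0$ and
\[
\lambda u\le\cP_0u+h\le\cP\beta+h\le C_0\eps.
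\]
So in all cases $\lambda(u-\beta)\le C_0\eps$ on $G$. Hence $|\{\lambda u>C_0\eps\}|\le2C_1J(h,\eps)$. This is trivially true also when $C_1J(h,\eps)\ge1$. Now \eqref{B} follows from \eqref{Jint}.
\end{proof}

\subsection{$L_p$-estimates in $\R^d$ and proof of Theorem \ref{T3}}

Let $P_t^j$ be the semigroup of the L\'evy process generated by $L_j$, and put
\[
L_j^\eps=\eps^{-1}(P_\eps^j-I).
\]
These are L\'evy operators with finite L\'evy measures and symbols $\psi_j^\eps=(e^{\eps\psi_j}-1)/\eps$. They satisfy \textbf{S}$(2K)$. Indeed, with $\rho_j=-\Re\psi_j$,
\[
|\Im\psi_k^\eps|\le|\Im\psi_k|\wedge\eps^{-1}\le K\sum_j\rho_j\wedge\eps^{-1},\qquad-\Re\psi_j^\eps\ge\frac{1-e^{-\eps\rho_j}}\eps\ge\frac{\rho_j\wedge\eps^{-1}}2.
\]
For $\varphi\in C_0^\infty$ we have $L_j^\eps\varphi=\eps^{-1}\int_0^\eps P^j_tL_j\varphi\,dt$. Hence $L_j^\eps\varphi\to L_j\varphi$ in $L_p$ for $1\le p<\infty$, and $\|L_j^\eps\varphi\|_\infty\le\|L_j\varphi\|_\infty$. The same holds for the adjoints. We write $\cF^\eps$ and $\cP_0^\eps$ for the nonlinear operators built from the $L_j^\eps$.

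From now on $r$ is the exponent of Section 3 for the parameters $(N,\delta,2K)$. We set $p_1=2r$ and $p_0=p_1+1$.

\begin{proposition}\label{whole}
Let \textbf{F}$(\delta)$ and \textbf{S}$(K)$ hold, $p_1\le p<\infty$, $\lambda>0$, and let $V\ge0$ be bounded and continuous on $\R^d$. Then \eqref{A} and \eqref{B} hold for all $u\in H_p(\R^d)$. They also hold for the operators $L_j^\eps$ and all $u\in L_p(\R^d)$, with constants independent of $\eps$.
\end{proposition}

\begin{proof}
Let $u\in C_0^\infty$. Apply Lemma \ref{disc} to the $L_j^\eps$, and Proposition \ref{fin} to the resulting operators on the groups $G_n$, with $V$ replaced by its averages over the small cubes. The inequalities do not depend on the normalization of the measure, and $F$ is Lipschitz. Letting $n\to\infty$, we obtain \eqref{A} and \eqref{B} for the $L_j^\eps$. These operators are bounded, so the inequalities extend to $u\in L_p$. Letting $\eps\to0$ for $u\in C_0^\infty$, we obtain them for the $L_j$. They extend to $H_p$ by density.
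\end{proof}

Theorem \ref{T3} follows from \eqref{B} with $V=0$, because $L_0u+\sum_ka_kL_ku\le\cP_0u$.

Apply \eqref{B} to $\pm(u-w)$ and use \eqref{leg}. This gives
\begin{equation}\label{stab}
\lambda\|u-w\|_p\le C\,\|\lambda(u-w)-\cF[u]+\cF[w]\|_p,\qquad u,w\in H_p,\ \lambda>0.
\end{equation}
The same inequality holds for $\cF^\eps$ and $u,w\in L_p$.

\subsection{Proof of Theorem \ref{T1}}

Uniqueness follows from \eqref{stab}. Taking $w=0$ there, we see that any solution satisfies $\lambda\|u\|_p\le C\|f\|_p$. Hence $\|\cF[u]\|_p\le C\|f\|_p$, and \eqref{A} gives the remaining estimate. For existence we use the following lemma.

\begin{lemma}\label{minty}
Let $u\in H_p$ and $g\in L_p$. Suppose that, with a fixed constant $C$,
\begin{equation}\label{mi}
\mu\|u-w\|_p\le C\|\mu(u-w)-g+\cF[w]\|_p\quad\text{for all }w\in C_0^\infty,\ \mu>0.
\end{equation}
Then $\cF[u]=g$.
\end{lemma}

\begin{proof}
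By density, \eqref{mi} holds for $w\in H_p$. Take $w=u-\varphi/\mu$ with $\varphi\in C_0^\infty$, and let $\mu\to\infty$. We get $\|\varphi\|_p\le C\|\varphi-g+\cF[u]\|_p$. Now let $\varphi\to g-\cF[u]$ in $L_p$.
\end{proof}

\emph{Approximate solutions.} Let $f\in C_0^\infty$. Let $\mathbb X$ be the Banach space of continuous functions that vanish at infinity and belong to $L_{p_1}$. The map $\cF^\eps$ is Lipschitz on $\mathbb X$. So $\lambda-\cF^\eps$ is a bijection of $\mathbb X$ for large $\lambda$, by the contraction principle.

By the maximum principle, \eqref{stab} holds for $\cF^\eps$ on $\mathbb X$ with $p=\infty$ and $C=1$. It also holds with $p=p_1$. Thus the inverse $R_\lambda$ of $\lambda-\cF^\eps$, whenever it exists, has Lipschitz constant at most $C/\lambda$ on $\mathbb X$. The equation with parameter $\lambda'$ can be written as $u=R_\lambda(f+(\lambda-\lambda')u)$. It is therefore solvable if $|\lambda-\lambda'|<\lambda/C$. Repeating this step we reach every $\lambda>0$. Let $u^\eps\in\mathbb X$ solve
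\[
\lambda u^\eps-\cF^\eps[u^\eps]=f.
\]

\emph{Compactness.} By the maximum principle and translation invariance, the $u^\eps$ are uniformly bounded and uniformly Lipschitz. They also tend to zero at infinity uniformly in $\eps$. To see this, take a smooth $\vartheta\ge0$ with $\vartheta(0)=0$ and $\vartheta=1$ outside the unit ball. Let $\vartheta_R=\vartheta((\cdot-x_0)/R)$. Then
\[
|\cP_0^\eps\vartheta_R|\le\omega(R):=\delta^{-1}\sum_j\|L_j\vartheta_R\|_\infty,
\]
and $\omega(R)\to0$ as $R\to\infty$. If $\operatorname{dist}(x_0,\operatorname{supp}f)\ge R$, the function
\[
w=\lambda^{-1}\|f\|_\infty\big(\vartheta_R+\lambda^{-1}\omega(R)\big)\ge0
\]
satisfies $\lambda w-\cP_0^\eps w\ge|f|$. On the other hand, $\lambda(\pm u^\eps)-\cP_0^\eps(\pm u^\eps)\le|f|$. So $\pm u^\eps-w$ has no positive maximum, and $|u^\eps(x_0)|\le\lambda^{-2}\|f\|_\infty\omega(R)$.

Consequently $u^\eps\to u$ uniformly along a sequence $\eps\to0$. The $u^\eps$ are bounded in $L_{p_1}$ and $p>p_1$, so $u^\eps\to u$ in $L_p$ as well.

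\emph{Passage to the limit.} By Proposition \ref{whole}, the functions $L_j^\eps u^\eps$ are bounded in $L_p$. They converge to $L_ju$ as distributions. So $u\in H_p$ by Lemma \ref{core}. Write \eqref{stab} for $\cF^\eps$, with $u^\eps$, a function $w\in C_0^\infty$, and $\mu$ in place of $\lambda$. Since $\cF^\eps[u^\eps]=\lambda u^\eps-f$, in the limit we obtain \eqref{mi} with $g=\lambda u-f$. By Lemma \ref{minty}, $u$ solves \eqref{ell}.

For general $f\in L_p$, choose $f_n\in C_0^\infty$ with $f_n\to f$ in $L_p$. The corresponding solutions $u_n$ converge in $L_p$ by \eqref{stab}, and they are bounded in $H_p$. So their limit $u$ is in $H_p$. Passing to the limit in \eqref{stab} gives \eqref{mi} with $g=\lambda u-f$, and Lemma \ref{minty} applies again. \qed

\subsection{Proof of Theorem \ref{T2}}

a) Replacing $L_0$ by $L_0-\partial_t$ does not change $\Re\psi_0$. So \textbf{S}$(K)$ holds on $\R^{d+1}$, and Theorem \ref{T1} and Proposition \ref{whole} apply there. Write $\widetilde\cP_0=\cP_0-\partial_t$.

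We first localize \eqref{B} in time. For $S\in\R$ let $\chi(t)=(1+e^{n(t-S)})^{-1}$ and $V=-\chi'/\chi\in[0,n]$. If $w\in H_p(\R^{d+1})$, then $\chi w\in H_p(\R^{d+1})$ and
\[
(\lambda+V)\chi w-\widetilde\cP_0(\chi w)=\chi(\lambda w-\widetilde\cP_0w).
\]
Apply \eqref{B} to $\chi w$ and let $n\to\infty$. For $\lambda>0$ we get
\begin{equation}\label{loc}
\lambda\|w_+\|_{L_p(\{t<S\})}\le C\|(\lambda w-\widetilde\cP_0w)_+\|_{L_p(\{t<S\})}.
\end{equation}
In particular, a solution given by Theorem \ref{T1} on $\R^{d+1}$ vanishes for $t<0$ if the right-hand side does. Now let $w\in\mathcal H_p(E)$, $\lambda\ge0$ and $\mu>0$. Applying \eqref{loc} with $S=T$ to $e^{-\mu t}w$, with $\lambda+\mu$ in place of $\lambda$, we find
\begin{equation}\label{wt}
(\lambda+\mu)\|e^{-\mu t}w_+\|_{L_p(E)}\le C\|e^{-\mu t}(\lambda w-\widetilde\cP_0w)_+\|_{L_p(E)}.
\end{equation}
With $\mu=1/T$, \eqref{wt} and \eqref{leg} give uniqueness and the bound for $\|u\|_{L_p(E)}$.

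For $g\in L_p(E)$, let $U[g]\in H_p(\R^{d+1})$ be the solution given by Theorem \ref{T1} with parameter $\lambda+1/T$ and right-hand side $1_E(f+g/T)$. Its restriction to $E$ is in $\mathcal H_p(E)$. By \eqref{wt} and \eqref{leg}, the map $g\mapsto U[g]|_E$ has Lipschitz constant at most $C/(\mu T)$ in the norm $\|e^{-\mu t}g\|_{L_p(E)}$. For large $\mu$ it is a contraction, and its fixed point $u$ solves \eqref{par}. By Theorem \ref{T1}, the left side of \eqref{pe} is at most
\[
Cp\,\|f+u/T\|_{L_p(E)}\le Cp\,\|f\|_{L_p(E)}.
\]

b) Let $L=L_0+\dots+L_N$ and $\psi=\psi_0+\dots+\psi_N$. By translation in $t$, the hypothesis gives a constant $c$ such that
\[
\|L_ku\|_p\le c\,\|(\lambda+\partial_t-L)u\|_p,\qquad u\in C_0^\infty(\R^{d+1}),\ \lambda>0.
\]
By density this holds for $u\in W^{2,p}(\R^{d+1})$. In particular it holds for $u=(\lambda+\partial_t-L)^{-1}f$ with $f$ in the Schwartz class. Hence the continuous function $\psi_k(\xi)/(\lambda+i\tau-\psi(\xi))$ is a Fourier multiplier on complex $L_p$ of norm at most $2c$. It is therefore bounded by $2c$. Take $\tau=\Im\psi(\xi)$ and let $\lambda\to0$. We obtain $|\psi_k(\xi)|\le2c\,|\Re\psi(\xi)|$. \qed

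\section{Appendix}

\subsection{The space $H_p$}

By Taylor's formula, every $A\in\mathfrak L$ and its adjoint $A^*\in\mathfrak L$ are bounded from $W^{2,p}$ to $L_p$ for $1\le p\le\infty$. So for $u\in L_p$ the distribution $Au$ is defined by $\varphi\mapsto\int uA^*\varphi$.

\begin{lemma}\label{core}
Let $1<p<\infty$ and $u\in L_p(\R^d)$. Then $u\in H_p(\R^d)$ if and only if $L_ju\in L_p(\R^d)$ for $0\le j\le N$.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, mollification commutes with the $L_j$. So the mollifications of $u$ converge to $u$ in the norm of $H_p$. Each of them lies in $W^{2,p}$. It is therefore a limit of $C_0^\infty$ functions in $W^{2,p}$, and hence in $H_p$.
\end{proof}

\subsection{Approximation by finite groups}

Divide $\R^d$ into dyadic cubes of side $2^{-n}$, and let $\Pi_n$ be the operator of averaging over these cubes. Let $Q_n=[-n,n)^d$ and $G_n=(2^{-n}\mathbf Z/2n\mathbf Z)^d$. We identify functions on $G_n$ with functions on $\R^d$ that are constant on the cubes and $2n$-periodic in each variable.

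\begin{lemma}\label{disc}
Let $L_ju=\int[u(\cdot+y)-u]\,\pi_j(dy)$, where the $\pi_j$ are finite measures, and assume \textbf{S}$(K)$. Then the operators $L_{j,n}=\Pi_nL_j$ on $G_n$ have the form considered in Section 3 and satisfy \eqref{form}. If $u\in C_0^\infty$ and $u_n$ is the periodic extension of $\Pi_nu|_{Q_n}$, then for $1\le p<\infty$
\[
\|u_n-u\|_{L_p(Q_n)}+\sum_j\|L_{j,n}u_n-L_ju\|_{L_p(Q_n)}\to0\quad\text{as }n\to\infty.
\]
\end{lemma}

\begin{proof}
The operator $L_{j,n}$ commutes with the translations of $G_n$ and annihilates constants. Also, $L_{j,n}+\pi_j(\R^d)I$ preserves positivity. So $L_{j,n}$ has the required form. For a complex function $g$ on $G_n$, with Fourier coefficients $\hat g(\xi)$ as a periodic function on $\R^d$,
\[
(2n)^{-d}\int_{Q_n}\bar gL_{j,n}g\,dx=(2n)^{-d}\int_{Q_n}\bar gL_jg\,dx=\sum_\xi\psi_j(\xi)|\hat g(\xi)|^2.
\]
Thus \eqref{sector} implies \eqref{form}.

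If the $\pi_j$ have compact support, then for large $n$ we have $u_n=\Pi_nu$ and $L_{j,n}u_n=\Pi_nL_j\Pi_nu$ on $Q_n$. The convergence follows, since $\Pi_n\to I$ strongly in $L_p$. In general, write $\pi_j$ as a compactly supported measure plus a measure of mass at most $\eps$. The second part contributes an operator of norm at most $2\eps$, both on $L_p(\R^d)$ and on periodic functions with the $L_p(Q_n)$-norm. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} R. Ba\~nuelos and K. Bogdan, L\'evy processes and Fourier multipliers, \emph{J. Funct. Anal.} 250 (2007), 197--213.

\bibitem{BE} H. Brezis and L. C. Evans, A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators, \emph{Arch. Rational Mech. Anal.} 71 (1979), 1--13.

\bibitem{C} L. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, \emph{Ann. of Math.} 130 (1989), 189--213.

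\bibitem{CS} L. Caffarelli and L. Silvestre, The Evans--Krylov theorem for nonlocal fully nonlinear equations, \emph{Ann. of Math.} 174 (2011), 1163--1187.

\bibitem{DJK} H. Dong, P. Jung and D. Kim, Boundedness and $L_p$-estimates for non-local operators with square-Dini continuous coefficients, arXiv:2611.31039.

\bibitem{DK} H. Dong and D. Kim, On $L_p$-estimates for a class of non-local elliptic equations, \emph{J. Funct. Anal.} 262 (2012), 1166--1199.

\bibitem{DR} H. Dong and J. Ryu, $L_p$-estimates for nonlocal equations with general L\'evy measures, arXiv:2512.24704.

\bibitem{DZ} H. Dong and H. Zhang, On Schauder estimates for a class of nonlocal fully nonlinear parabolic equations, arXiv:1604.00101.

\bibitem{E} L. C. Evans, On solving certain nonlinear partial differential equations by accretive operator methods, \emph{Israel J. Math.} 36 (1980), 225--247.

\bibitem{FS} E. B. Fabes and D. W. Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, \emph{Duke Math. J.} 51 (1984), 997--1016.

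\bibitem{GS} N. Guillen and R. W. Schwab, Aleksandrov--Bakelman--Pucci type estimates for integro-differential equations, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 111--157.

\bibitem{JX} Y. Jiang and L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162.

\bibitem{Ki} S. Kitano, $W^{\sigma,p}$ a priori estimates for fully nonlinear integro-differential equations, preprint, 2022.

\bibitem{Kr} N. V. Krylov, \emph{Sobolev and Viscosity Solutions for Fully Nonlinear Elliptic and Parabolic Equations}, Amer. Math. Soc., 2018.

\bibitem{MV} V. G. Maz'ya and I. E. Verbitsky, Form boundedness of the general second-order differential operator, \emph{Comm. Pure Appl. Math.} 59 (2006), 1286--1329.

\bibitem{MP} R. Mikulevi\v cius and C. Phonsom, On $L^p$-theory for parabolic and elliptic integro-differential equations with scalable operators in the whole space, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5 (2017), 472--519.

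\bibitem{MW} T. S. Motzkin and W. Wasow, On the approximation of linear elliptic differential equations by difference equations with positive coefficients, \emph{J. Math. Physics} 31 (1953), 253--259.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026.

\bibitem{PV} S. Petermichl and A. Volberg, Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular, \emph{Duke Math. J.} 112 (2002), 281--305.

\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007), 557--578.

\bibitem{Si} L. Silvestre, On the differentiability of the solution to the Hamilton--Jacobi equation with critical fractional diffusion, \emph{Adv. Math.} 226 (2011), 2020--2039.

\bibitem{W} L. Wang, On the regularity theory of fully nonlinear parabolic equations: I, \emph{Comm. Pure Appl. Math.} 45 (1992), 27--76.

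\bibitem{Z} X. Zhang, $L^p$-maximal regularity of nonlocal parabolic equations and applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013), 573--614.

\end{thebibliography}

\end{document}
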